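\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\step}[1]{\smallskip\noindent{\bf Step #1.}}

\title[Asymptotic spreading of a continuum of competitors]{Asymptotic spreading of a continuum of competitors: The position of the cane toads front}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The nonlocal cane toads equation describes the invasion of an open habitat by a continuum of competitors with different diffusion rates. We prove that its total density passes from $1$ to $0$ at
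$$x=\alpha_*t^{3/2}-\beta_*t^{5/6}+o(t^{5/6}),$$
where $\alpha_*\approx1.3151$ and $\beta_*\approx1.54$ are explicit in terms of the Airy function. We also identify the type that prevails at each location behind the front. The constant $\alpha_*$ was found by Calvez, Henderson, Mirrahimi, Turanova and Dumont, who located the front in a weak sense. The convergence of the front position, the saturation of the wake and the second term are new. No comparison principle is available. The proof combines geometric optics with an entropy estimate which excludes thin vacant corridors behind the front.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the spreading of a continuum of competitors which share one resource and differ in their motility. In non-dimensional form, the model is
\begin{equation}\label{eq:main}
\begin{cases}
\partial_tu=\theta\,\partial_{xx}u+\partial_{\theta\theta}u+u(1-\rho), & t>0,\ x\in\R,\ \theta>1,\\
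\rho(t,x)=\int_1^\infty u(t,x,\theta)\,d\theta,\\
\partial_\theta u(t,x,1)=0,\qquad u(0,\cdot,\cdot)=u_0.
\end{cases}
\end{equation}
Here $u$ is the density of individuals with diffusion rate $\theta$, and $\rho$ is the total density. Thus \eqref{eq:main} is a Lotka-Volterra competition-diffusion system with infinitely many components, equal competition coefficients, and mutation between neighboring components. It was proposed in \cite{BCMV,B+} to explain the accelerating invasion of cane toads in Australia. We assume
$$
{\rm(H)}\qquad u_0\ge0\text{ is bounded, continuous, non-trivial, and supported in }(-\infty,C_0]\times[1,C_0].
$$
A solution always means a nonnegative classical solution which is bounded on bounded time intervals.

The co-invasion of an open habitat by competitors goes back to Shigesada and Kawasaki \cite{SK}. For two species, the speeds were determined by Girardin and Lam \cite{GL} and by Liu, Liu and Lam \cite{LLL}, the latter using the geometric optics method of Freidlin \cite{Fr} and Evans and Souganidis \cite{ES}. The slower front can be \emph{nonlocally pulled}: the ancestors of the individuals found there have avoided competition by traveling along the faster front. See also \cite{HS,LLL3} and the survey \cite{LWY}. In these works the leading front is a Fisher-KPP front, and the others are determined from it one at a time. For finitely many types with a common competition term and no mutation, Shu and Xiao \cite{SX} showed that the fastest type spreads at its own Fisher-KPP speed.

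In \eqref{eq:main} there is no fastest type, and the front is pulled along its own past. The order $t^{3/2}$ of its position was predicted in \cite{B+} and established in \cite{BHR}. When $\rho$ is replaced by $u$, so that distinct types do not compete, the front is at $\frac43t^{3/2}$ to leading order \cite{BMR,BHR}. Calvez, Henderson, Mirrahimi, Turanova and Dumont \cite{CHMTD} discovered that this is false for \eqref{eq:main}. They solved the variational problem in which paths must stay ahead of the curve $x=\alpha t^{3/2}$, and found one self-consistent value $\alpha_*\approx1.315$. Arguing by contradiction, they showed that $\alpha_*$ lies between the lower limit of the rear edge of the front and the upper limit of its leading edge, both divided by $t^{3/2}$.

To our knowledge it has remained open whether these limits agree, and whether $\rho$ approaches $1$ behind the front. There are two difficulties. First, a vacant corridor of microscopic width in the wake would be enough to change the variational problem. Second, the front acts on itself through a delayed negative feedback, which could sustain oscillations. Our goal is to settle both points and to determine the next term in the expansion.

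\subsection{Main results}
We first define the constants. Let $-a_1\approx-2.338$ be the largest zero of the Airy function. For $\zeta\ge-0.4$, set
$$
R=-\frac{\Ai'}{\Ai},\qquad I(\zeta)=\int_\zeta^\infty\Ai^2,\qquad G=2RR'-\frac12,\qquad y=\Big(1+\frac{R}{R'^2}\Big)^{1/2}.
$$
The equation $RR'=(y+\frac12)/(y+1)^2$ has a unique root $\zeta_0\approx-0.3933$; see Appendix \ref{app:B}. With $R,R',y$ evaluated at $\zeta_0$, put
\begin{equation}\label{eq:const}
\tau=y^{-2},\quad B=(2yR'-R'-R^2)^{-1/2},\quad \alpha_*=\tfrac43B^{3/2},\quad p_1=B^{1/2}yR',\quad \theta_*=\tau B\,\frac{R'+R^2}{R'^2}.
\end{equation}
Finally, let
\begin{equation}\label{eq:beta}
m=B^{\frac12}\int_{\zeta_0}^\infty\Big(\frac{\tau I}{I(\zeta_0)}\Big)^{\frac13}G\,d\zeta,\qquad
\A=a_1B^{\frac23}\int_{\zeta_0}^\infty\Big(\frac{\tau I}{I(\zeta_0)}\Big)^{\frac13}\Big(\frac G{R'}\Big)^{\frac23}d\zeta,\qquad
\beta_*=\frac{\A}{p_1+m}.
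\end{equation}
Numerically, $\alpha_*\approx1.3151$, $\beta_*\approx1.54$, $\theta_*\approx0.969$ and $\tau\approx0.453$.

\begin{theorem}\label{thm:1}
Let $u$ be a solution of \eqref{eq:main} with initial data satisfying {\rm(H)}. Then, for each small $\eta>0$,
$$
\begin{cases}
\displaystyle\lim_{t\to\infty}\ \sup_{x\ge\alpha_*t^{3/2}-(\beta_*-\eta)t^{5/6}}\rho(t,x)=0,\\[3mm]
\displaystyle\lim_{t\to\infty}\ \sup_{\eta t^{3/2}\le x\le\alpha_*t^{3/2}-(\beta_*+\eta)t^{5/6}}|\rho(t,x)-1|=0.
\end{cases}
$$
\end{theorem}

The second result says that each location keeps the type which colonized it.

\begin{theorem}\label{thm:2}
Under the same assumption, for each $\eta>0$ there is $c>0$ such that, for large $t$,
$$
\sup_{x\ge\eta t^{3/2}}\ \int_{\{|\theta-\theta_*(x/\alpha_*)^{2/3}|\ge\eta t\}}u(t,x,\theta)\,d\theta\le e^{-ct}.
$$
\end{theorem}

To explain the exponent $5/6$, consider the minimizing path that reaches the front at time $t$. It follows the front on $[0,\tau t]$, and then runs strictly ahead of it. During the first stage it is pressed against the front by a force of order $t^{-3/2}$, while its diffusion rate is of order $t$. It is therefore confined to a layer of width $t^{5/6}$. This confinement costs a factor $\exp(-\A t^{1/3})$, which delays the front. The delay in turn relaxes the constraint on later paths, and this accounts for the term $m$ in \eqref{eq:beta}. Costs of order $t^{1/3}$ are known for branching Brownian motion and Fisher-KPP equations with a prescribed time-dependent variance \cite{FZ,NRR,MZ}. Here they are produced by competition, in an autonomous equation.

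\begin{remark}
For compactly supported $u_0$, the mirror statements hold for $x<0$. We make no claim about the region $|x|=o(t^{3/2})$, or about the profile of the front.
\end{remark}

\subsection{Outline of main ideas}
\begin{enumerate}
\item On the scale $x\sim\sqrt t$, mutation disappears and \eqref{eq:main} becomes a competition system for a measure on the set of diffusion rates. We construct a bounded entropy for this system. A covering argument over many scales then shows that no path of bounded mean speed spends a positive fraction of its time in vacant parts of the wake (Lemma \ref{lem:corridor}).
\item This justifies the variational description of the rate function. An upper bound on the past positions of the front gives a lower bound on its present position, and conversely. The composition of the two bounds is a contraction, which yields $\alpha_*$ and Theorem \ref{thm:2}.
\item We repeat the argument on the scale $t^{5/6}$. The Airy eigenvalue enters the upper bound through a weighted $L^2$ estimate, in the spirit of \cite{NRR}. It enters the lower bound through a logarithmic estimate of the type used by Nash \cite{Na}.
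\end{enumerate}

\subsection{Organization of the paper}
Section \ref{sec:2} collects a priori estimates and describes the minimizing path. The leading term and Theorem \ref{thm:2} are obtained in Section \ref{sec:3}, and Theorem \ref{thm:1} is proved in Section \ref{sec:4}. Lemma \ref{lem:corridor} and Proposition \ref{prop:path} are proved in the appendices.

\section{Preliminaries}\label{sec:2}

We write $Y(t)=\alpha_*t^{3/2}$ and $Y_b(t)=Y(t)+bt^{5/6}$. Let $(X,\Theta)$ be the diffusion generated by $\theta\partial_{xx}+\partial_{\theta\theta}$ and reflected at $\theta=1$, with semigroup $P_\sigma$. Given $\Theta$, the process $X$ is an independent Brownian motion run with the clock $2\int\Theta$. Since $P_\sigma$ is symmetric,
\begin{equation}\label{eq:kernel}
\int_1^\infty P_\sigma f(x,\theta)\,d\theta=\iint f(x',\theta')\,k_\sigma(x-x',\theta')\,dx'd\theta',
\end{equation}
where $k_\sigma(\cdot,\theta')$ is the expectation, for $\Theta_0=\theta'$, of the centered Gaussian density with variance $2\int_0^\sigma\Theta\ge2\sigma$.

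\begin{lemma}\label{lem:apriori}
For all $p,q\ge0$,
\begin{equation}\label{eq:free}
u(t,x,\theta)\le\|u_0\|_\infty\exp\Big\{-p(x-C_0)-q\theta+C_0(q+p^2t)+t+\int_0^t(q+p^2s)^2ds\Big\}.
\end{equation}
For $t\ge1$,
\begin{equation}\label{eq:gauss}
u\le Ce^{t-(\theta-C_0)^2/4t},\qquad u\le Ct,\qquad\rho\le Ct^2.
\end{equation}
For large $t$ we have $\int_{3t}^\infty\theta u\,d\theta\le e^{-t}$ for all $x$, and $\rho\le e^{-t/2}$ for $x\ge2t^{3/2}$.
\end{lemma}

\begin{proof}
Let $q(s)=q+p^2(t-s)$. Then $\exp\{-px-q(s)\theta+\int_0^s(1+q(\cdot)^2)\}$ is a super-solution on $[0,t]$ of the equation with $\rho=0$. This gives \eqref{eq:free}. The Gaussian bound and the last two assertions follow by taking $p=0$, $q=(\theta-C_0)^+/2t$, and $p=t^{-1/2}$, $q=1/10$.

For the polynomial bounds we adapt an argument of Turanova \cite{Tu}. Let $M$ be the supremum of $u$ up to time $t$. We may assume $M>e\|u_0\|_\infty+1$. By the Gaussian bound, $\rho\le CtM$ up to time $t$. After translating in $x$ and passing to a limit if necessary, $M$ is attained at a point $(t_0,x_0,\theta_0)$ with $t_0\ge1$. The equation gives $\rho(t_0,x_0)\le1$. Reflect evenly at $\theta=1$, and apply the interior gradient estimate in the variables $(x/\sqrt{\theta_0},\theta)$ on a cylinder of radius $(tM)^{-1/2}$. It gives $|\partial_\theta u|\le CM\sqrt{tM}$ on the cylinder of half that radius. Hence $1\ge\rho(t_0,x_0)\ge cM/\sqrt{tM}$, that is, $M\le Ct$.
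\end{proof}

For $t\ge0$, $x\in\R$ and $\theta\ge0$, define the half-relaxed limit
$$
w(t,x,\theta)=\liminf_{T\to\infty,\ (t',x',\theta')\to(t,x,\theta)}-\frac1T\log u(Tt',T^{3/2}x',T\theta').
$$
It is lower semicontinuous, and $w(\lambda t,\lambda^{3/2}x,\lambda\theta)=\lambda w(t,x,\theta)$. By Lemma \ref{lem:apriori}, $w\ge0$, the zeros of $w(1,\cdot,\cdot)$ satisfy $x,\theta\le2$, and $w(0,x,\theta)=\infty$ unless $x\le0$ and $\theta=0$.

For $K\subset(0,\infty)\times\R$, let $K_T=\{(Tt,T^{3/2}x):(t,x)\in K\}$. We call an open set $W\subset(0,\infty)\times\R$ \emph{neutral} if, for each compact $K\subset W$ and all $\lambda,C>0$,
\begin{equation}\label{eq:neutral}
\lim_{T\to\infty}\frac1T\log\sup_{t,\theta\le CT,\ x\in\R}\E_{x,\theta}\exp\Big(\lambda\int_0^t\big[(1-\rho)^+\chi_{K_T}\big](t-\sigma,X_\sigma)\,d\sigma\Big)=0.
\end{equation}
The empty set is neutral. Along a path $(x(s),\theta(s))$ in $\R\times[0,\infty)$ we write
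$$
L=\frac{\dot x^2}{4\theta}+\frac{\dot\theta^2}{4},\qquad\text{with the convention }0/0=0.
$$

\begin{lemma}\label{lem:paths}
Let $W$ be neutral and $w(t,x,\theta)<\infty$. Then there is an $H^1$ path on $[0,t]$, ending at $(x,\theta)$, such that
\begin{equation}\label{eq:dpp}
w(t,x,\theta)\ge w(s,x(s),\theta(s))+\int_s^t\big[L-\chi_{\{(\sigma,x(\sigma))\notin W\}}\big]d\sigma\qquad\text{for all }s\in[0,t].
\end{equation}
In particular, $x(0)\le0$ and $\theta(0)=0$.
\end{lemma}

\begin{proof}
The process $(T^{-3/2}X_{T\sigma},T^{-1}\Theta_{T\sigma})$ is a continuous function of its starting point, of $1/T$, and of two independent Brownian motions with variance $1/T$. By Schilder's theorem and the contraction principle \cite{DZ}, it satisfies the large deviation upper bound with speed $T$ and good rate function $\int L$, along any convergent sequence of starting points.

Fix $s<t$ and a compact set $K\subset W$. In the Feynman-Kac formula between the times $Ts$ and $Tt$, use
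$$1-\rho\le\chi_{(\operatorname{Int}K_T)^c}+(1-\rho)^+\chi_{K_T},$$
and separate the last term by H\"older's inequality with exponents $r>1$ and $r'$. By \eqref{eq:neutral}, the separated factor is $e^{o(T)}$. The other factor is estimated by Varadhan's upper bound, which applies because $u\le CT$. Thus
$$
w(t,x,\theta)\ge\inf\Big\{w(s,x(s),\theta(s))+\int_s^t\big[L/r-\chi_{\{(\sigma,x(\sigma))\notin\operatorname{Int}K\}}\big]d\sigma\Big\},
$$
the infimum being over paths ending at $(x,\theta)$. Such paths with $\int L$ bounded form a compact set for uniform convergence, and the functional is lower semicontinuous. Letting $r\to1$ and $K\uparrow W$, we obtain a path satisfying \eqref{eq:dpp} for this value of $s$.

Concatenating such paths along dyadic partitions, and using compactness again, we obtain one path that works for all dyadic $s$. By lower semicontinuity it works for all $s$.
\end{proof}

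If $p(s)$ and $q(s)$ satisfy $\dot q=-p^2$, then Young's inequality gives
\begin{equation}\label{eq:young}
L\ge\frac d{ds}(px+q\theta)-\dot px-q^2+\frac14(\dot\theta-2q)^2.
\end{equation}
With the convention $\sup\emptyset=0$, we define
$$
\overline\alpha=\sup\{a>0:\ w(1,a,\theta)=0\text{ for some }\theta\},\qquad\alpha_0=\sup\{a>0:\ w(1,a,0)=0\}.
$$
These suprema are attained when they are positive. By Lemma \ref{lem:paths} with $W=\emptyset$, each zero of $w(1,\cdot,\cdot)$ is reached by a path with $\int_0^1L\le1$. Using \eqref{eq:young} with $(p,q)=(1,1-s)$ and with $(p,q)=(\sqrt2,1-2s)$, we obtain
\begin{equation}\label{eq:rough}
\overline\alpha\le\tfrac43,\qquad\alpha_0\le\tfrac{4}{3\sqrt2}<1.
\end{equation}

Next we describe $u$ on the scale $x\sim\sqrt t$. Let $\Phi(y)=((1-y^2)^+)^2$ and, for a constant $l\ge2$,
$$
N(t,x)=x^{-1/3}\int\rho(t,x')\,\Phi\Big(\frac{x'-x}{l\,x^{1/3}}\Big)dx'.
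$$

\begin{lemma}\label{lem:local}
Fix $a>\alpha_0$.
\begin{itemize}
\item[\rm(a)] For large $t$ and $x\ge at^{3/2}$, we have $\rho+\sqrt t\,|\partial_x\rho|\le C$.
\item[\rm(b)] Let $T_k\to\infty$, $T_k/C\le t_k\le CT_k$ and $x_k\ge at_k^{3/2}$. Let $\mu_k(s,y)$ be the image of the measure $u(t_k+s,x_k+\sqrt{T_k}\,y,\theta)\,d\theta$ under $\theta\mapsto d=\theta/T_k$. Then a subsequence converges, weakly in $d$ and locally uniformly in $(s,y)$, to a bounded solution of
\begin{equation}\label{eq:mu}
\partial_s\mu=d\,\partial_{yy}\mu+(1-|\mu|)\mu\qquad\text{in }\R^2.
\end{equation}
Here $|\mu|$ is the total mass. The limit is supported in an interval $[d_-,d_+]\subset(0,\infty)$ which depends only on $a$ and $C$.
\item[\rm(c)] For each $\eta\in(0,1)$ there are $l\ge2$ and $c>0$ such that
$$N(t_2,x)\ge\min\{c,\ e^{(1-\eta)(t_2-t_1)}N(t_1,x)\}$$
whenever $x$ is large, $t_1\le t_2$, $at_2^{3/2}\le x\le2t_1^{3/2}$ and $N(t_1,x)\ge e^{-t_1/2}$.
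\end{itemize}
\end{lemma}

\begin{proof}
Fix $a'\in(\alpha_0,a)$. By the definition of $\alpha_0$ and \eqref{eq:free}, there is $\delta>0$ such that $u\le e^{-\delta t}$ when $x\ge a't^{3/2}$, $\theta\le\delta t$ and $t$ is large.

Consider \eqref{eq:kernel} and its $x$-derivative, for $\sigma\le1$, $x\ge at^{3/2}$, and $f=u$ or $f=(1-\rho)u$. By \eqref{eq:gauss}, each of the following contributes $O(\sigma^{-1/2}e^{-ct})$: the region $x'<a't^{3/2}$, the region $\theta'\notin[\delta t,3t]$, and the event that $\Theta$ moves by more than $\delta t/2$. In the remaining part, the variances are comparable to $\sigma t$.

(a) Let $\psi$ be the probability density proportional to $e^{-\sqrt{1+y^2}}$, and $M(s)=\int\rho(s,x+\sqrt t\,y)\psi(y)\,dy$. Integrating \eqref{eq:main} and using Jensen's inequality gives $M'\le CM-M^2+1$ on $[t-2,t]$. Hence $M(t-1)\le C$. Since $u(t)\le eP_1u(t-1)$, we obtain $\rho(t,x)\le CM(t-1)+o(1)\le C$. This holds for every $a>\alpha_0$. The gradient bound then follows from Duhamel's formula, as $\sigma^{-1/2}$ is integrable.

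(b) Insert a continuous test function of $\Theta_\sigma/T_k$ in \eqref{eq:kernel}. The same bounds give equicontinuity. As $\Theta/T_k$ is asymptotically constant on bounded time intervals, Duhamel's formula passes to the limit.

(c) Write $N=N(t,x)$. By (a), there is $c>0$ such that $N<c$ forces $\rho\le\eta/3$ on the support of the weight. Since $\Phi''\ge-4\Phi$, in this case
$$
\partial_tN\ge\Big(1-\frac\eta3-\frac{12\,t}{l^2x^{2/3}}\Big)N-Ce^{-t}.
$$
It remains to choose $l$, before $c$, so that $12\,a^{-2/3}l^{-2}\le\eta/3$.
\end{proof}

We call the solutions in (b) \emph{local limits}. Let $\mathcal E$ be the class of solutions of \eqref{eq:mu} in $\R^2$ that are supported in $[d_-,d_+]$ and satisfy $c\le|\mu|\le C$, for given positive constants $d_\pm,c,C$. The heat kernels with $d\in[d_-,d_+]$ and their derivatives obey common Gaussian bounds. Hence the usual potential estimates show that $\mathcal E$ is bounded in $C^{1,2}$, with values in the space of measures under the total variation norm.

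These kernels also obey a common Gaussian lower bound. Therefore a local limit belongs to such a class $\mathcal E$ whenever $N\ge c$ holds, for large $k$, on each bounded set of $(s,y)$.

The next lemma excludes vacant corridors. Its proof is given in Appendix \ref{app:A}.

\begin{lemma}\label{lem:corridor}
For each $\eta\in(0,1)$ there is $n_0$ with the following property. Let $\mu\in\mathcal E$ and $n\ge n_0$. Let $y_0,\dots,y_{n-1}$ be integers with $\sum|y_{k+1}-y_k|\le n/\eta$. Then fewer than $\eta n$ of the squares $[k,k+1]\times[y_k,y_k+1]$ contain a point where $|\mu|\le1-\eta$.
\end{lemma}

Finally we describe the minimizing path. It was found in \cite{CHMTD}, together with its connection to the Airy function. We need some further properties, and give a complete derivation in Appendix \ref{app:B}.

\begin{proposition}\label{prop:path}
There are continuous, piecewise $C^1$ functions $\xi,\vartheta,p,q$ on $(0,1]$ with the following properties, where $F=-\dot p$ and $\Lambda(s)=\int_0^s(1+q^2-FY)$.
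\begin{itemize}
\item[\rm(a)] $\dot\xi=2\vartheta p$, $\dot\vartheta=2q$, $\dot q=-p^2$, and $\int_0^1(\vartheta p^2+q^2)=1$. Moreover $\xi(0+)=\vartheta(0+)=0$ and $(\xi,\vartheta,p,q)(1)=(\alpha_*,\theta_*,p_1,0)$.
\item[\rm(b)] On $(0,\tau)$, $\xi=Y$ and $0<FY\le0.3$. On $(\tau,1)$, $\xi>Y$ and $F=0$.
\item[\rm(c)] $\Lambda(1)=p_1\alpha_*$. On $(0,\tau]$, $\Lambda=s+sq^2+pY/4$ and $|\vartheta-2sq|\le2pY$.
\item[\rm(d)] $\vartheta\ge\theta_*s$, $\vartheta p^2\le C$, $0\le q\le C\log(2/s)$, and $c/\log(2/s)\le\sqrt s\,p\le C$.
\item[\rm(e)] $m=\int_0^\tau s^{5/6}F\,ds$ and $\A=a_1\int_0^\tau(\vartheta F^2)^{1/3}ds$. Moreover
$$m<\tfrac12p_1,\qquad1<\tfrac32\alpha_*p_1<2,\qquad1.29<\alpha_*<\tfrac43.$$
\end{itemize}
\end{proposition}

For a final time $t$ and $0<s\le t$, we use the rescaled functions
$$
(\hat\xi,\hat\vartheta,\hat p,\hat q,\hat F,\hat\Lambda)(s)=(t^{3/2}\xi,\ t\vartheta,\ t^{-1/2}p,\ q,\ t^{-3/2}F,\ t\Lambda)(s/t).
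$$

\section{The leading term via geometric optics}\label{sec:3}

We begin with a lower bound along the minimizing path. It is stated with the precision needed in Section \ref{sec:4}.

\begin{lemma}\label{lem:lower}
Fix a large $s_1$, and let $t\to\infty$.
\begin{itemize}
\item[\rm(a)] Let $-\beta_*\le b=b(t)=o(t^{2/3})$. Suppose $\rho(s,x)\le1/s$ for $s_1\le s\le t$ and $x\ge Y_b(s)$. Then
$$\int_{Y_b(t)}^{Y_b(t)+\sqrt t}\rho(t,x)\,dx\ge\exp\big\{-\big[(p_1+m)b+\A+o(1+|b|)\big]t^{1/3}\big\}.$$
\item[\rm(b)] If $a>\max\{\overline\alpha,\alpha_*\}$, then
$$\int_{at^{3/2}}^{at^{3/2}+\sqrt t}\rho(t,x)\,dx\ge\exp\big\{-\big[(a/\alpha_*)^{4/3}-1+o(1)\big]t\big\}.$$
\end{itemize}
\end{lemma}

\begin{proof}
We first prove (a). Fix $\eta>0$.

\step1 We construct a moving probability density.

The number $a_1$ is the principal Dirichlet eigenvalue of $-\partial_{yy}+y$ on $(0,\infty)$. Choose $\varphi\in C_c^\infty(0,C_\varphi)$ with $\int\varphi^2=1$, such that $J_1=\int y\varphi^2$ and $J_2=\int\varphi'^2$ satisfy $(J_1+J_2)\A/a_1<\A+\eta$. Next choose a positive $\lambda\in C^1(0,1]$, equal to $s^{5/6}$ near $0$, such that
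\begin{equation}\label{eq:lambda}
\int_0^1\big(J_1F\lambda+J_2\vartheta\lambda^{-2}\big)ds\le\A+\eta.
\end{equation}
This is done by approximating $(\vartheta/F)^{1/3}$ on $(0,\tau)$ and $+\infty$ on $(\tau,1)$. The value $\lambda(1)>0$ can be prescribed as small as we like. Set
$$
\ell(s)=\min\big\{t^{5/6}\lambda(s/t),\ (1+t-s)\sqrt t/C_\varphi\big\},\qquad g(s)=\min\{bs^{5/6},s^{3/2}\}.
$$
Let $Z_1,Z_2$ be independent random variables. The density of $Z_1$ is $\varphi^2$, and that of $Z_2$ is the square of an even function in $C_c^\infty(-1,1)$. For $s_1\le s\le t$, let $n(s,\cdot,\cdot)$ be the density of
$$
\big(\hat\xi+g+\ell Z_1,\ \hat\vartheta+\sqrt s\,Z_2\big).
$$
Its support lies in $\{\theta>1\}$. Since $\hat\xi\ge Y$, the hypothesis and Lemma \ref{lem:apriori} give $\rho\le1/s$ there. The density is transported by the velocities $v_1=2\hat\vartheta\hat p+\dot g+\dot\ell Z_1$ and $v_2=2\hat q+Z_2/(2\sqrt s)$.

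\step2 We estimate $\iint n\log u$.

Put $f=\log u$. Integrating by parts and completing squares,
\begin{align*}
\frac d{ds}\iint nf&=\iint n\Big[1-\rho+\theta(\partial_xf)^2+\Big(v_1-\frac{\theta\partial_xn}n\Big)\partial_xf+(\partial_\theta f)^2+\Big(v_2-\frac{\partial_\theta n}n\Big)\partial_\theta f\Big]\\
&\ge1-\E\Big[\frac{v_1^2}{4\theta}\Big]-\hat q^2-\frac{J_2\hat\vartheta}{\ell^2}-\frac{\dot\ell}{2\ell}-\frac Cs.
\end{align*}
Because $Z_2$ is symmetric, $\E[1/\theta]\le(1+C/s)/\hat\vartheta$. Also $v_1^2/\hat\vartheta$ is bounded. Hence
$$
\E\Big[\frac{v_1^2}{4\theta}\Big]\le\hat\vartheta\hat p^2+\hat p\,(\dot g+J_1\dot\ell)+\frac{C(\dot g^2+C_\varphi^2\dot\ell^2)}{s}+\frac Cs.
$$
We integrate over $[s_1,t]$. By Proposition \ref{prop:path}(a), $\int(1-\hat q^2-\hat\vartheta\hat p^2)\ge-s_1$. An integration by parts gives
$$
\int_{s_1}^t\hat p\,(\dot g+J_1\dot\ell)\le\Big[(p_1+m)b+J_1\int_0^1F\lambda\Big]t^{1/3}+O(1).
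$$
Furthermore, $\int\dot g^2/s\le C(1+|b|^{3/2})=o(1+|b|)\,t^{1/3}$.

The second expression in the definition of $\ell$ is active only on a final interval of length $(C_\varphi\lambda(1)+o(1))t^{1/3}$. There $\dot\ell^2/s$ and $\hat\vartheta/\ell^2$ are bounded independently of $\lambda$. So these terms cost at most $\eta t^{1/3}$ if $\lambda(1)$ is small. Elsewhere $|\dot\ell|\le Cs^{-1/6}$, so $\dot\ell^2/s$ has bounded integral. Together with \eqref{eq:lambda}, this yields
$$
\Big[\iint n\log u\Big]_{s=s_1}^{s=t}\ge-\big[(p_1+m)b+\A+2\eta+o(1+|b|)\big]t^{1/3}.
$$

\step3 Conclusion.

At time $s_1$, the support of $n$ lies in $\{|x|\le C,\ \theta\le C\log t\}$. There $u(s_1)\ge cP_{s_1}u_0\ge ce^{-C\theta^2}$, by the conditionally Gaussian form of $X$. So the initial term is at least $-C\log^2t$.

At time $t$, we have $n\le C/t$, and $n$ is supported in $Y_b(t)\le x\le Y_b(t)+\sqrt t$. Jensen's inequality proves (a).

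For (b), the definition of $\overline\alpha$ and Lemma \ref{lem:apriori} give $\rho(s,x)\le1/s$ for $x\ge as^{3/2}$ and large $s$. Repeat the proof with $b=0$ and the path $(r^3\xi,r^2\vartheta,rp,r^2q)$, where $r^3=a/\alpha_*$. This path solves the same differential equations, and its action is $r^4$.
\end{proof}

Set $\underline\alpha=\alpha_*^2/\max\{\overline\alpha,\alpha_*\}$. By \eqref{eq:rough} and Proposition \ref{prop:path}(e), we have $\underline\alpha>1>\alpha_0$.

\begin{lemma}\label{lem:wake}
Let $W=\{(t,x):\alpha_0t^{3/2}<x<\underline\alpha t^{3/2}\}$. For each compact $K\subset W$, the local limits along points of $K_T$ belong to one class $\mathcal E$. Moreover, $W$ is neutral and $\alpha_0=0$.
\end{lemma}

\begin{proof}
\step1 We bound $N$ from below.

Let $\alpha_0<a'<a''<\underline\alpha$. Choose $a>\max\{\overline\alpha,\alpha_*\}$ with $a<1.35$ and $\alpha_*^2/a>a''$. Given $a't^{3/2}\le x\le a''t^{3/2}$, put $t_1=(x/a)^{2/3}$. Then
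$$t/t_1\ge(a/a'')^{2/3}>(a/\alpha_*)^{4/3}.$$
Apply Lemma \ref{lem:lower}(b) at time $t_1$, and then Lemma \ref{lem:local}(c) with $\eta$ small. We obtain $N(t,x)\ge c$ for large $t$. This proves the first assertion.

\step2 We prove \eqref{eq:neutral}.

Let $K'\subset W$ be a compact neighborhood of $K$. Choose $C'$ so large that $\Theta$ exceeds $C'T$ before time $CT$ with probability at most $e^{-\lambda CT}$. This event contributes at most $1$ to the expectation in \eqref{eq:neutral}.

Fix a small $\eta>0$ and an integer $n\ge\max\{n_0,1/\eta\}$, with $n_0$ given by Lemma \ref{lem:corridor} for the local limits along $K'_T$. Cut time into blocks of length $n$, and consider a block which starts with $\Theta\le C'T$. Let $o_k$ be the oscillation of $X/\sqrt T$ on its $k$-th unit interval. Gaussian tail bounds show that, as $T\to\infty$, the event
$$\textstyle\sum_k(2o_k+1)\le n/\eta$$
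fails with probability at most $e^{(C''-1/\eta)n}+o(1)$, where $C''$ depends only on $C'$. For small $\eta$ and large $T$, this is at most $e^{-\lambda n}$.

Suppose the event holds. If the block starts outside $K'_T$, it does not reach $K_T$. Otherwise select, for each unit time interval, a rescaled unit square visited by the path. Whenever possible, select one containing a point where $\rho\le1-\eta$. By Lemma \ref{lem:corridor} and compactness, for large $T$ this is possible in fewer than $\eta n$ intervals. So the integral of $(1-\rho)^+$ over the block is at most $2\eta n$.

By the Markov property, each block contributes a factor of at most $e^{2\lambda\eta n}+1$. The upper limit in \eqref{eq:neutral} is therefore at most $C(2\lambda+1)\eta$, and $\eta$ is arbitrary.

\step3 We show $\alpha_0=0$.

Otherwise $w(1,\alpha_0,0)=0$. The path of Lemma \ref{lem:paths} then satisfies $\int_s^1L\le1-s$ for all $s$. By the Cauchy-Schwarz inequality, $\theta(s)\le2(1-s)$ and $|x(s)-\alpha_0|\le2(1-s)^{3/2}$. Hence $(s,x(s))\in W$ for all $s<1$ close to $1$.

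Now \eqref{eq:dpp} shows that the path is constant near $s=1$, and that $w(s,\alpha_0,0)=0$ there. By scaling, $w(1,\alpha_0s^{-3/2},0)=0$. This contradicts the definition of $\alpha_0$.
\end{proof}

\begin{proposition}\label{prop:first}
We have $\underline\alpha=\alpha_*$. If $w(t,x,\theta)=0$ with $x>0$, then $x\le Y(t)$ and $\theta=\theta_*(x/\alpha_*)^{2/3}$.
\end{proposition}

\begin{proof}
Let $w(1,a,\theta)=0$. Take the path of Lemma \ref{lem:paths} for $W=\{0<x<\underline\alpha t^{3/2}\}$, and write $\chi(s)=\chi_{\{(s,x(s))\notin W\}}$. Let $s_0$ be the last time in $[0,\tau]$ at which $x(s)\le0$, and set $\Psi=px+q\theta-\Lambda$ along the path.

By Proposition \ref{prop:path}(b), we have $Fx-\chi\ge F\underline\alpha s^{3/2}-1$ on $(s_0,1)$. Also $\int s^{3/2}F\le m$. Hence \eqref{eq:young} gives
$$
\int_{s_0}^1(L-\chi)\ge\Psi(1)-\Psi(s_0+)-m(\alpha_*-\underline\alpha)+\frac14\int_{s_0}^1(\dot\theta-2q)^2.
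$$
If $s_0>0$, Proposition \ref{prop:path}(c) gives, with all functions evaluated at $s_0$,
$$
\int_0^{s_0}(L-\chi)\ge\frac{\theta^2}{4s_0}-s_0\ge q\theta-s_0q^2-s_0\ge\Psi+\frac{pY}4.
$$
If $s_0=0$, then $\theta(s)\le Cs^{1/2}$ and $0\le x(s)\le Cs^{3/4}$, so that $\Psi(0+)=0$. In this case we set $(pY)(0)=0$. In both cases,
\begin{equation}\label{eq:calib}
0\ge p_1(a-\alpha_*)-m(\alpha_*-\underline\alpha)+\frac14(pY)(s_0)+\frac14\int_{s_0}^1(\dot\theta-2q)^2.
\end{equation}
Since $m<p_1/2$, it follows that
$$\overline\alpha-\alpha_*\le\tfrac12(\alpha_*-\underline\alpha)\le\tfrac12(\overline\alpha-\alpha_*)^+.$$
Thus $\overline\alpha\le\alpha_*$ and $\underline\alpha=\alpha_*$. If $a=\alpha_*$, then \eqref{eq:calib} forces $s_0=0$ and $\dot\theta=2q$, so that $\theta=\theta_*$. By scaling, this proves the claim for $x\ge Y(t)$.

Finally, let $w(t,x,\theta)=0$ with $0<x<Y(t)$. Followed backward in time, the path in \eqref{eq:dpp} is constant and consists of zeros of $w$, as long as it stays in $W$. Hence $w(s,x,\theta)=0$ at the time $s$ for which $Y(s)=x$, and $\theta=\theta_*s$.
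\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
By Lemma \ref{lem:apriori} we may restrict to $x\le2t^{3/2}$ and $\theta\le3t$. On the corresponding compact set, $w(1,\cdot,\cdot)$ is positive by Proposition \ref{prop:first}. Being lower semicontinuous, it has a positive minimum there.
\end{proof}

\begin{remark}\label{rmk:KPP}
By Theorem \ref{thm:2}, every local limit in $\{x\ge\eta t^{3/2}\}$ is carried by a single value of $d$. Its mass is thus a bounded entire solution of the Fisher-KPP equation. If this mass has a positive infimum, it equals $1$, by comparison with the logistic equation. In view of Lemma \ref{lem:wake} and Proposition \ref{prop:first}, we conclude that $\rho\to1$ uniformly for $\eta\le x/t^{3/2}\le\alpha_*-\eta$. Moreover $\rho$ is exponentially small for $x/t^{3/2}\ge\alpha_*+\eta$.
\end{remark}

\section{Estimating the second term}\label{sec:4}

Define the leading and rear edges of the front by
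$$
X^+(t)=\sup\{x:\rho(t,x)\ge1/t\},\qquad X^-(t)=\inf\{x\ge Y(t)/8:\rho(t,x)\le1/2\},
$$
and their deviations by
$$
e^+(t)=\frac{(X^+(t)-Y_{-\beta_*}(t))^+}{t^{5/6}},\qquad e^-(t)=\frac{(Y_{-\beta_*}(t)-X^-(t))^+}{t^{5/6}}.
$$
By Remark \ref{rmk:KPP}, $e^\pm(t)=o(t^{2/3})$. By Proposition \ref{prop:path}(e), the constants
$$
\kappa=\frac m{p_1}\in\big(0,\tfrac12\big),\qquad\kappa'=\tfrac32\alpha_*(p_1+m)-1\in(0,2)
$$
satisfy $\kappa\kappa'<1$. In the next two propositions $s_1$ is large and fixed, $t\to\infty$, and $0\le b=b(t)=o(t^{2/3})$.

\begin{proposition}\label{prop:upper}
If $e^-\le b$ on $[s_1,t]$, then $e^+(t)\le\kappa b+o(1+b)$.
\end{proposition}

\begin{proof}
Put $b'=-\beta_*-b<0$, and let $\|\cdot\|$ be the norm of $L^2(\R\times(1,\infty))$.

\step1 We derive an energy inequality.

For $|r|\le1/32$ and $s_1\le s\le t$, define
$$
g_r(s,x,\theta)=u(s,x,\theta)\exp\big\{\hat px+\hat q\theta-\hat\Lambda+r(\theta-\hat\vartheta)-r^2s\big\}.
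$$
By \eqref{eq:free} and Proposition \ref{prop:path}(d), $g_r$ decays exponentially at infinity and $\|g_r(s_1)\|\le e^{C\log^2t}$. By Proposition \ref{prop:path}(a), $g=g_r$ solves
$$
\partial_sg=\theta\partial_{xx}g-2\theta\hat p\,\partial_xg+\partial_{\theta\theta}g-2(\hat q+r)\partial_\theta g-\big[\rho+\hat F(x-Y)\big]g,
$$
with $\partial_\theta g=(\hat q+r)g$ at $\theta=1$. Multiply by $g$ and integrate. The boundary terms cancel, and
\begin{equation}\label{eq:energy}
\frac12\frac d{ds}\|g\|^2\le-\iint\Big(\theta|\partial_xg|^2+\big[\rho+\hat F(x-Y)\big]g^2\Big).
\end{equation}
In particular, $\|g\|$ is nonincreasing on $[\tau t,t]$.

Now let $s\le\tau t$. By hypothesis, $\rho\ge1/2$ for $Y/8\le x<Y_{b'}$. Since $\hat FY\le0.3$,
\begin{equation}\label{eq:potential}
\rho+\hat F(x-Y)\ge b's^{5/6}\hat F+U-(1+\hat F|x|)\chi_{\{x<Y/8\}},\qquad
U=\begin{cases}\hat F\,(x-Y_{b'}),&x\ge Y_{b'},\\1/5,&x<Y_{b'}.\end{cases}
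\end{equation}
To control the last term, we combine the Gaussian bound in \eqref{eq:gauss} with Proposition \ref{prop:path}(c):
$$
g_r\le t^C\exp\Big\{\hat p\Big(x-\frac{3Y}{16}\Big)-\frac{(\theta-C_0-2(\hat q+r)s)^2}{4s}\Big\}.
$$
It follows that
\begin{equation}\label{eq:core}
\iint_{\{x<Y/8\}}(1+\hat F|x|)g_r^2\le t^Ce^{-\hat pY/8}\le t^Ce^{-cs/\log t}.
\end{equation}

\step2 We show that $g_0$ is concentrated near $\theta=\hat\vartheta$.

Discard $U$ and the gradient term. Then \eqref{eq:energy}--\eqref{eq:core} and Gronwall's lemma give
$$\|g_r(s)\|\le\exp(|b'|mt^{1/3}+C\log^2t)=e^{o(t)}.$$
Taking $r=\pm\delta/2$, we obtain, for each small $\delta>0$ and all $s\in[s_1,t]$,
\begin{equation}\label{eq:conc}
\iint_{\{|\theta-\hat\vartheta(s)|\ge\delta t\}}g_0^2\le e^{-\delta^2t/4}.
\end{equation}

\step3 We extract the Airy eigenvalue.

Fix a small $\eta>0$, and let $s\in[\eta t,\tau t]$ and $|\theta-\hat\vartheta(s)|\le\delta t$. By scaling, the bottom of the spectrum of $-\theta\partial_{xx}+U$ on $\R$ is $(\theta\hat F^2)^{1/3}$ times that of
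$$
-\partial_{yy}+y^++\tfrac15(\theta\hat F^2)^{-1/3}\chi_{\{y<0\}}.
$$
The latter tends to $a_1$, because $\theta\hat F^2=O(t^{-2})$. Set
$$E(s)=(1-\eta)\,a_1(\hat\vartheta\hat F^2)^{1/3}\chi_{[\eta t,\tau t]}(s).$$
For $\delta$ small and $t$ large, \eqref{eq:energy}--\eqref{eq:conc} give
$$
\frac12\frac d{ds}\|g_0\|^2\le-\big(b's^{5/6}\hat F+E\big)\|g_0\|^2+t^Ce^{-cs/\log t}\qquad\text{on }[s_1,t].
$$
Since $b'<0$ and $\int_0^sE\le Cs^{1/3}$, the last term contributes only a factor $t^C$ in Gronwall's lemma. As $\eta$ is arbitrary and $\A=(p_1+m)\beta_*$, we conclude that
\begin{equation}\label{eq:L2}
\log\big\|u(t)\,e^{p_1(x-Y(t))/\sqrt t}\big\|=\log\|g_0(t)\|\le\big[mb-p_1\beta_*+o(1+b)\big]t^{1/3}.
\end{equation}

\step4 We pass to a pointwise bound.

For $\theta'\le3t$ we have $k_1\le1$ and $\int k_1(y,\theta')e^{2p_1y/\sqrt t}dy\le C$. So \eqref{eq:kernel}, \eqref{eq:gauss} and the Cauchy-Schwarz inequality give
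$$
\rho(t+1,x)\le C\sqrt t\,e^{-p_1(x-Y(t))/\sqrt t}\|g_0(t)\|+e^{-t}.
$$
The proposition follows from this and \eqref{eq:L2}, both applied with $t-1$ in place of $t$.
\end{proof}

\begin{proposition}\label{prop:lower}
If $e^+\le b$ on $[s_1,t]$, then for each small $\eta>0$, $\rho(t,x)\to1$ uniformly for
$$\eta t^{3/2}\le x\le Y_{-\beta_*}(t)-\big[\kappa'b+\eta(1+b)\big]t^{5/6}.$$
In particular, $e^-(t)\le\kappa'b+o(1+b)$.
\end{proposition}

\begin{proof}
By Remark \ref{rmk:KPP} we may assume $x\ge t^{3/2}$. Define $t'\in[t/2,t]$ by $x=Y_{b-\beta_*}(t')$. On $[t/2,t]$, the derivative of $Y_{b-\beta_*}$ is at most $(\frac32\alpha_*+o(1))\sqrt t$. By the definition of $\kappa'$, for large $t$,
$$
t-t'\ge\big[(p_1+m)b+\tfrac\eta3(1+b)\big]t^{1/3}.
$$
On the other hand, Lemma \ref{lem:lower}(a), applied at time $t'$ with $b-\beta_*$ in place of $b$, gives
$$
\log N(t',x)\ge-\big[(p_1+m)b+o(1+b)\big]t^{1/3}.
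$$
By Lemma \ref{lem:local}(c), with a growth rate sufficiently close to $1$, we obtain $N(t,x)\ge c$.

These inequalities leave a margin of order $t^{1/3}$. Hence the same bound holds at $(t+s,x+\sqrt t\,y)$ for $(s,y)$ in any bounded set, once $t$ is large. Every local limit along these points therefore has mass bounded below, and Remark \ref{rmk:KPP} shows that this mass is $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Fix $s_1$ and let $b^\pm(t)=\sup_{[s_1,t]}e^\pm=o(t^{2/3})$. Choose $\delta>0$ with $(\kappa+\delta)(\kappa'+\delta)<1$. Propositions \ref{prop:upper} and \ref{prop:lower} give
$$
b^+(t)\le(\kappa+\delta)b^-(t)+C,\qquad b^-(t)\le(\kappa'+\delta)b^+(t)+C.
$$
Hence $e^+$ and $e^-$ are bounded.

Let $E^\pm=\limsup_{t\to\infty}e^\pm(t)$. Apply the propositions again, with constants $b>E^\mp$ and with $s_1$ large enough. We obtain $E^+\le\kappa E^-$ and $E^-\le\kappa'E^+$, so that $E^\pm=0$.

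The first limit in the theorem follows from $E^+=0$. The second follows from Proposition \ref{prop:lower} with an arbitrarily small constant $b>0$.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:corridor}}\label{app:A}

Write $h=1-|\mu|$. Logarithmic entropies are classical for Lotka-Volterra systems, and an entropy method is used in \cite{SX} to exclude traveling waves between nonzero equilibria when there are finitely many types. We need an entropy that stays bounded for an arbitrary measure $\mu$. The covering argument in Step 4 is modeled on those of partial regularity theory.

\begin{proof}[Proof of Lemma \ref{lem:corridor}]
Let $\varepsilon\in(0,1/4]$ be a power of $2$, to be chosen later. Constants without the subscript $\varepsilon$ do not depend on $\varepsilon$.

\step1 We group the types.

Partition $[d_-,d_+]$ into finitely many intervals $D_j$ of length at most $\sigma$, with midpoints $d_j$. Let $V_j=(v_{j,k})_{k\ge0}\in\ell^2$, where $v_{j,k}$ is the integral of $((d-d_j)/\sigma)^k$ over $D_j$ with respect to $\mu$. Put $v_j=v_{j,0}$ and $v=(v_j)_j$. With $S$ the left shift on $\ell^2$,
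$$
\partial_sV_j=(d_j+\sigma S)\partial_{yy}V_j+hV_j.
$$
Each $v_j$ is either positive everywhere or identically zero, and we discard those of the second kind. Set $z_j=(v_{j,k}/v_j)_{k\ge1}$, so that $|z_j|^2\le1/3$. Define
$$
f_j=f(V_j)=\log\big[v_j(1-\varepsilon|z_j|^2)\big].
$$
The function $f$ satisfies $Df(V_j)\cdot V_j=1$, $|Df|\le C/v_j$ and $|D^2f|\le C/v_j^2$. A direct calculation gives
$$
\Gamma_j:=-D^2f(\partial_yV_j,\partial_yV_j)=(\partial_yf_j)^2+\frac{2\varepsilon|\partial_yz_j|^2}{1-\varepsilon|z_j|^2}\ge c\,\varepsilon\,\frac{|\partial_yV_j|^2}{v_j^2}.
$$
Let $J_j=Df\cdot(d_j+\sigma S)\partial_yV_j$. If $\sigma$ is a small multiple of $\varepsilon$, the chain rule yields
\begin{equation}\label{eq:fj}
\partial_sf_j\ge h+\partial_yJ_j+\tfrac12d_-\Gamma_j,\qquad|J_j|\le2d_+\Gamma_j^{1/2}.
\end{equation}

\step2 We construct the entropy.

Let $\gamma=d_-/(8d_+)$ and let $\pi=(\pi_j)$ be a probability vector. Define
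$$
\Sigma=\sum_j\pi_j^{1-\gamma}e^{\gamma f_j},\qquad\nu_j=\frac{\pi_j^{1-\gamma}e^{\gamma f_j}}\Sigma,\qquad H_\pi=|\mu|-1-\frac1\gamma\log\Sigma.
$$
By H\"older's inequality $\Sigma\le|\mu|^\gamma$, so $H_\pi\ge0$. Put $\Gamma=\sum\nu_j\Gamma_j$ and $J=\sum\nu_jJ_j$. Since $\partial_y\nu_j=\gamma\nu_j(\partial_yf_j-\sum_i\nu_i\partial_yf_i)$, we have
$$\Big|\sum_jJ_j\,\partial_y\nu_j\Big|\le2\gamma d_+\Gamma=\tfrac14d_-\Gamma.$$
Moreover $\partial_s|\mu|=\partial_{yy}P+h|\mu|$, where $P$ is the first moment of $\mu$, which is bounded. Therefore \eqref{eq:fj} gives
$$
\partial_sH_\pi\le\partial_{yy}P-\partial_yJ-h^2-\tfrac14d_-\Gamma,\qquad|J|\le2d_+\Gamma^{1/2}.
$$
Let $Q$ be an interval of length $\ell\ge1$, and $3Q$ the concentric interval of length $3\ell$. Testing with the square of a cutoff function, we obtain
\begin{equation}\label{eq:cacc}
\int_{s}^{s'}\!\!\int_Q\big(h^2+\tfrac18d_-\Gamma\big)\le\int_{3Q}H_\pi(s,y)\,dy+\frac{C(s'-s)}\ell.
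\end{equation}

\step3 We draw two consequences for $\mathcal D=h^2+|\partial_yv|^2$.

First take $\pi$ uniform. Since $c\le|\mu|\le C$, we have $H_\pi\le C_\varepsilon$ and
$$\Gamma\ge c_\varepsilon\sum_j v_j^{\gamma-2}(\partial_yv_j)^2\ge c_\varepsilon|\partial_yv|^2.$$
Thus
\begin{equation}\label{eq:budget}
\int_s^{s'}\!\!\int_Q\mathcal D\le C_\varepsilon\Big(\ell+\frac{s'-s}\ell\Big),\qquad\int_s^{s'}\!\!\int_Qh^2\le C\Big(\ell+\frac{s'-s}\ell\Big).
\end{equation}
The second bound follows from the first with $\varepsilon=1/4$.

Next suppose that $\int_{3Q}\mathcal D(s,y)\,dy\le\delta/\ell$. Then the oscillation of $v(s,\cdot)$ on $3Q$ is at most $\sqrt{3\delta}$, and $|h|\le\sqrt\delta$ at some point of $3Q$. Take $\pi=v/|\mu|$ at that point. If $\delta=\delta_\varepsilon$ is small enough, uniform continuity gives $H_\pi(s,\cdot)\le\varepsilon$ on $3Q$. By \eqref{eq:cacc},
\begin{equation}\label{eq:small}
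\int_{3Q}\mathcal D(s,y)\,dy\le\frac{\delta_\varepsilon}\ell\quad\Longrightarrow\quad\int_s^{s+2\varepsilon\ell^2}\!\!\int_Qh^2\le C_1\varepsilon\ell.
\end{equation}

\step4 The covering argument.

Call a square of the given sequence \emph{vacant} if $h\ge\eta$ at one of its points. As $h$ is uniformly Lipschitz, each vacant square has $\iint h^2\ge c_0=c_0(\eta)>0$. We now fix $\varepsilon$ with $C_1\varepsilon<c_0\eta^2/24$. From here on, constants may depend on $\eta$ and $\varepsilon$, but not on $n$, $\ell$ or $\mu$. Suppose that at least $\eta n$ squares are vacant.

Let $\ell$ be a power of $2$ with $1/\varepsilon\le\ell\le\sqrt n$. Tile the plane by boxes of width $\ell$ and duration $\varepsilon\ell^2$. The sequence of squares can be cut into at most $3n/(\eta\ell)$ pieces, each of duration and variation at most $\ell$. So it meets at most $12n/(\eta\ell)$ boxes.

Call a box \emph{heavy} if it contains at least $\eta^2\ell/24$ vacant squares. The other boxes together contain at most $\eta n/2$ vacant squares. By \eqref{eq:budget}, no box contains more than $C\ell$ of them. Hence the number of heavy boxes lies between $cn/\ell$ and $Cn/\ell$.

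To a heavy box $[s_0,s_0+\varepsilon\ell^2]\times Q$ we attach the \emph{slices} $\{s\}\times3Q$ with $s_0-\varepsilon\ell^2<s<s_0$. By \eqref{eq:small} and the choice of $\varepsilon$, each slice has $\int\mathcal D\,dy>\delta_\varepsilon/\ell$. Measured in time, the slices of scale $\ell$ have total measure between $cn\ell$ and $Cn\ell$. Almost every point lies in at most three of them.

Now use only the scales $\ell=M^i$, where $M$ is a large power of $2$. At each scale, remove the slices that meet a slice of a smaller scale. A slice of a smaller scale meets at most five slices of scale $\ell$. So the removed measure is at most $5Cn\ell/(M-1)$, which is less than $cn\ell/2$ for $M$ large.

The remaining slices of each scale carry $\iint\mathcal D\ge c'n$, and those of different scales are disjoint. They all lie in a square of side $Cn$, on which $\iint\mathcal D\le Cn$ by \eqref{eq:budget}. The number of scales is therefore bounded independently of $n$. This is impossible for large $n$.
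\end{proof}

\section{Proof of Proposition \ref{prop:path}}\label{app:B}

\begin{proof}[Proof of Proposition \ref{prop:path}]
\step1 We study $R$ on $[-0.4,\infty)$.

There $R>0$, and $R\sim\sqrt\zeta$ at infinity. Since $I=\Ai'^2-\zeta\Ai^2$, we have $R'=R^2-\zeta=I/\Ai^2>0$. With $\omega=RR'$,
$$
R''=2\omega-1,\qquad\omega'=R'^2+R(2\omega-1),\qquad\omega''=3R'(2\omega-1)+2R\omega'.
$$
If $\omega\ge1/2$ at some point, this persists, and $R$ grows at least linearly. So $\omega<1/2$ and $R'$ is decreasing. If $\omega'\le0$ at some point, then $\omega''<0$ from there on, and $\omega\to-\infty$. So $\omega$ is increasing, and
\begin{equation}\label{eq:omega}
0<1-2\omega<R'^2/R.
\end{equation}
The power series or the standard tables of $\Ai$ give the following values, to within $10^{-4}$.
$$
\begin{array}{c|ccccc}
\zeta&-0.40&-0.39&0&0.5&1\\\hline
R&0.4954&0.5019&0.7290&0.9707&1.1763\\
R'&0.6454&0.6419&0.5315&0.4423&0.3837\\
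\omega&0.3198&0.3221&0.3874&0.4294&0.4514
\end{array}
$$
The function $\omega-(y+\frac12)/(y+1)^2$ is increasing. It is about $-0.002$ at $-0.40$ and about $0.001$ at $-0.39$. Hence $\zeta_0$ exists, is unique, and lies between these points. The table and monotonicity then give
$$
1.479<y(\zeta_0)<1.490,\qquad0.641<R'(\zeta_0)<0.646,\qquad0.98<B<1.
$$
Treating $[\zeta_0,0]$, $[0,\frac12]$, $[\frac12,1]$ and $[1,\infty)$ separately, we also obtain
\begin{equation}\label{eq:GR}
0<GR'\le0.2\qquad\text{on }[\zeta_0,\infty).
\end{equation}

\step2 We construct the path on $(0,\tau]$.

Define $\zeta(s)\ge\zeta_0$ by $s=\tau I(\zeta)/I(\zeta_0)$, so that $s\dot\zeta=-R'$. Set
$$
\xi=Y,\qquad\vartheta=\frac{Bs}{R'},\qquad q=BR,\qquad p=\sqrt{\frac Bs}\,R'.
$$
The three differential equations in (a) follow from $R''=2\omega-1$. Furthermore,
$$
F=\frac{Gp}s,\qquad pY=\tfrac43B^2R's,\qquad\vartheta-2sq=\frac{Bs(1-2\omega)}{R'}.
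$$
Thus $0<FY\le0.3$ by \eqref{eq:GR}, and $|\vartheta-2sq|\le2pY$ by \eqref{eq:omega}.

\step3 We construct the path on $[\tau,1]$.

Set $p=p(\tau)=p_1$ and $q=p_1^2(1-s)$, and continue $\vartheta$ and $\xi$ by their differential equations. In this step $R,R',\omega,y$ are evaluated at $\zeta_0$. Let $\sigma=(1-\tau)/\tau=R/R'^2$. This identity makes $q$ continuous at $\tau$. For $0\le z\le\sigma$,
$$
\frac{\vartheta(\tau+\tau z)}{\vartheta(\tau)}=1+\omega\Big(2z-\frac{z^2}\sigma\Big),\qquad\text{so that}\qquad\frac{\xi(1)}{Y(\tau)}=1+\frac32\sigma+\omega\sigma^2.
$$
Since $\sigma=y^2-1$, the equation for $\zeta_0$ says that the last quantity is $y^3$. Hence $\xi(1)=\alpha_*$. Also $\vartheta(1)p_1^2=B^2(R'+R^2)$, which means $\vartheta(1)=\theta_*$.

The function $\xi-Y$ has a double zero at $\tau$ and a zero at $1$, and its fourth derivative is negative. Its second derivative at $\tau+$ equals $2\vartheta(\tau)F(\tau-)>0$. Suppose it had another zero $s'\in(\tau,1)$. By the interpolation remainder formula it would have the sign of $-(s-\tau)^2(s-s')(s-1)$, which is negative near $\tau$. This is a contradiction, so (b) holds.

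\step4 We verify the remaining assertions.

Let $H=\vartheta p^2+q^2$. Differentiating, and using $s\dot\xi=\frac32\xi$ where $F\ne0$, we find
$$
\int_0^sH=\tfrac32p\xi+q\vartheta-sH,\qquad\Lambda=p\xi+q\vartheta+s-\int_0^sH.
$$
At $s=1$ this gives $\int_0^1H=B^2(2yR'-R'-R^2)(\zeta_0)=1$ and $\Lambda(1)=p_1\alpha_*$. For $s\le\tau$ we have $s\vartheta p^2=\frac34pY$, so that $\Lambda=s+sq^2+pY/4$. This completes (a) and (c).

For (d), note that $\vartheta$ is concave. On $(0,\tau]$ we have $\vartheta p^2=B^2R'$, $1/(4R)\le R'\le1$, and $\zeta-\zeta_0\le\log(\tau/s)$. The stated bounds follow.

The two formulas in (e) reduce to \eqref{eq:beta} under the substitution $ds/s=-d\zeta/R'$. Finally, \eqref{eq:GR} and Step 1 give
$$
\frac m{p_1}=\frac{\sqrt\tau}{R'(\zeta_0)}\int_0^\tau s^{-2/3}GR'\,ds\le\frac{0.6\,\tau^{5/6}}{R'(\zeta_0)}<0.49,\qquad\tfrac32\alpha_*p_1=2B^2(yR')(\zeta_0)\in(1,1.93).
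$$
The bounds on $\alpha_*$ follow from those on $B$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BCMV} O. B\'enichou, V. Calvez, N. Meunier and R. Voituriez, Front acceleration by dynamic selection in Fisher population waves, \emph{Phys. Rev. E}, 86 (2012).
\bibitem{BMR} N. Berestycki, C. Mouhot and G. Raoul, Existence of self-accelerating fronts for a non-local reaction-diffusion equations, arXiv:1512.00903.
\bibitem{B+} E. Bouin, V. Calvez, N. Meunier, S. Mirrahimi, B. Perthame, G. Raoul and R. Voituriez, Invasion fronts with variable motility: phenotype selection, spatial sorting and wave acceleration, \emph{C. R. Math. Acad. Sci. Paris}, 350 (2012).
\bibitem{BHR} E. Bouin, C. Henderson and L. Ryzhik, Super-linear spreading in local and non-local cane toads equations, \emph{J. Math. Pures Appl.}, 108 (2017).
\bibitem{CHMTD} V. Calvez, C. Henderson, S. Mirrahimi, O. Turanova and T. Dumont, Non-local competition slows down front acceleration during dispersal evolution, \emph{Ann. H. Lebesgue}, 5 (2022); arXiv:1810.07634.
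\bibitem{DZ} A. Dembo and O. Zeitouni, \emph{Large Deviations Techniques and Applications}, 2nd ed., Springer, 1998.
\bibitem{ES} L. C. Evans and P. E. Souganidis, A PDE approach to geometric optics for certain semilinear parabolic equations, \emph{Indiana Univ. Math. J.}, 38 (1989).
\bibitem{FZ} M. Fang and O. Zeitouni, Slowdown for time inhomogeneous branching Brownian motion, \emph{J. Stat. Phys.}, 149 (2012).
\bibitem{Fr} M. Freidlin, Limit theorems for large deviations and reaction-diffusion equations, \emph{Ann. Probab.}, 13 (1985).
\bibitem{GL} L. Girardin and K.-Y. Lam, Invasion of open space by two competitors: spreading properties of monostable two-species competition-diffusion systems, \emph{Proc. Lond. Math. Soc.}, 119 (2019).
\bibitem{HS} M. Holzer and A. Scheel, Accelerated fronts in a two-stage invasion process, \emph{SIAM J. Math. Anal.}, 46 (2014).
\bibitem{LWY} K.-Y. Lam, C.-H. Wu and X. Yu, Invasion fronts in shifting habitats and competition systems: A Hamilton-Jacobi approach and nonlocal effects, arXiv:2607.29001.
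\bibitem{LLL} Q. Liu, S. Liu and K.-Y. Lam, Asymptotic spreading of interacting species with multiple fronts I: A geometric optics approach, \emph{Discrete Contin. Dyn. Syst.}, 40 (2020); arXiv:1908.05025.
\bibitem{LLL3} Q. Liu, S. Liu and K.-Y. Lam, Stacked invasion waves in a competition-diffusion model with three species, \emph{J. Differential Equations}, 271 (2021).
\bibitem{MZ} P. Maillard and O. Zeitouni, Slowdown in branching Brownian motion with inhomogeneous variance, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 52 (2016).
\bibitem{Na} J. Nash, Continuity of solutions of parabolic and elliptic equations, \emph{Amer. J. Math.}, 80 (1958).
\bibitem{NRR} J. Nolen, J.-M. Roquejoffre and L. Ryzhik, Power-like delay in time inhomogeneous Fisher-KPP equations, \emph{Comm. Partial Differential Equations}, 40 (2015).
\bibitem{SK} N. Shigesada and K. Kawasaki, \emph{Biological Invasions: Theory and Practice}, Oxford University Press, 1997.
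\bibitem{SX} H. Shu and D. Xiao, Fastest-species selection in critical multispecies competition-diffusion systems via an entropy approach, arXiv:2608.24253.
\bibitem{Tu} O. Turanova, On a model of a population with variable motility, \emph{Math. Models Methods Appl. Sci.}, 25 (2015).
\end{thebibliography}

\end{document}
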